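\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[space]{cite}
\makeatletter\def\@biblabel#1{\hfill#1.}\makeatother
\allowdisplaybreaks
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}

\begin{document}

\begin{center}
{\Large\bf Asymptotic stability of the kink\\ in the dilaton-axion theory}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

The kink of the $(1+1)$-dimensional dilaton-axion sigma model with a shift-invariant Higgs potential is proved to be asymptotically stable. After any smooth perturbation of the two fields that is small in the energy norm, the configuration near the soliton relaxes to a boosted kink, up to a dilaton shift. No symmetry of the perturbation is required. The result holds for all nonzero couplings outside a countable set, including all sufficiently weak ones. The number of internal modes grows without bound with the coupling, and the Fermi golden rule that damps them is established in every order.

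\medskip
\textit{Keywords}: dilaton-axion sigma model, kink, asymptotic stability, Fermi golden rule.

{\small PACS: 05.45.Yv, 11.10.Lm, 11.27.+d.}

\section*{Introduction}

A dilaton $\phi$ and an axion $\kappa$ occur together in low-energy string theory. Kechkin \cite{K1} supplied their sigma model with a potential that respects the dilaton shift $\phi\to\phi+\epsilon$, $\kappa\to e^{-\alpha\epsilon}\kappa$:
\begin{equation}\label{lag}
{\cal L}=\frac12\left[(\partial\phi)^2+e^{2\alpha\phi}(\partial\kappa)^2\right]-{\cal V}(I),\qquad I=e^{\alpha\phi}\kappa .
\end{equation}
For the Higgs potential ${\cal V}=\frac\lambda4(I^2-v^2)^2$ in $1+1$ dimensions he found the kink
\begin{equation}\label{kink}
\kappa=\kappa_0\tanh\frac{\mu x}2,\qquad
\phi=\phi_0-\frac1{2\alpha}\log\left(1+\alpha^2v^2\sech^2\frac{\mu x}2\right),
\end{equation}
where $\mu^2=2\lambda v^2(1+\alpha^2v^2)$ and $e^{\alpha\phi_0}\kappa_0=v$, and computed its mass. Kinks for related potentials were constructed in \cite{K2}. These results concern static fields. Here we show that (\ref{kink}) is the local final state of every nearby time-dependent solution.

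For a single scalar field, orbital stability of kinks is classical \cite{HPW}. Asymptotic stability in the energy space was proved for odd perturbations in \cite{KMM1,KM,CM}, and for general perturbations of kinks without internal modes in \cite{KMMV}. Chen, Li and Yang \cite{CLY} recently treated general perturbations with one internal mode whose second harmonic radiates. They also report independent work of Kowalczyk and Martel on scalar kinks with several modes. The general criteria of \cite{KM,CM,CLY} assume a repulsivity condition and the Fermi golden rule, that is, the nonvanishing of the amplitudes with which internal modes radiate \cite{SW}.

These theorems do not cover (\ref{kink}). The model contains a massless Goldstone field with derivative couplings. Moreover, the kink has at least two internal modes for every $\alpha\ne0$, and at strong coupling they radiate only in high orders. Sections 1--3 reduce stability in the presence of the Goldstone field to three spectral conditions. Sections 4 and 5 prove these conditions for the Higgs potential. Tools taken from the scalar theory are credited where they are used.

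\section{Adapted fields. Main result}

Changing the sign of $\phi$ if necessary, we take $\alpha>0$. Put
\[
\alpha\kappa=e^{\theta/2}\tanh\frac u2,\qquad e^{-\alpha\phi}=e^{\theta/2}\sech\frac u2,\qquad \alpha v=\sinh\frac\beta2 .
\]
Then $\alpha I=\sinh(u/2)$, and the dilaton shift is a translation of $\theta$. If $t$ and $x$ are measured in units of $1/\mu$, the Lagrangian is proportional to $\frac12(\partial u)^2+\frac12f^2(\partial\theta)^2-W(u)$, where
\begin{equation}\label{W}
f=\cosh\frac u2,\qquad W=\frac{(\cosh u-\cosh\beta)^2}{2\sinh^2\beta}.
\end{equation}
The equations of motion are
\begin{equation}\label{eom}
u_{tt}-u_{xx}+W'(u)=S:=ff_u(\theta_t^2-\theta_x^2),\qquad (f^2\theta_t)_t=(f^2\theta_x)_x .
\end{equation}
The densities $\cH_\theta=\frac12f^2(\theta_t^2+\theta_x^2)$ and $\cP_\theta=f^2\theta_t\theta_x$ satisfy
\begin{equation}\label{gold}
\partial_t\cH_\theta=\partial_x\cP_\theta-Su_t,\qquad
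\partial_t\cP_\theta=\partial_x\cH_\theta-Su_x,\qquad |S|,\,|\cP_\theta|\le\cH_\theta .
\end{equation}
The solution (\ref{kink}) becomes $\theta={\rm const}$, $u=H(x)$, with
\begin{equation}\label{H}
H=\log\frac{\cosh\frac{x+\beta}2}{\cosh\frac{x-\beta}2},\qquad H'=\frac{\sinh\beta}{\cosh x+\cosh\beta}.
\end{equation}
This profile is the double sinh-Gordon kink, whose linear stability is discussed in \cite{HKS}. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and pairing, and measure the initial perturbation by
\begin{equation}\label{delta}
\delta=\big(\|u-H\|_{H^1}+\|u_t\|+\|\theta_t\|+\|\theta_x\|\big)\big|_{t=0}.
\end{equation}

\medskip\noindent{\bf Theorem.} {\it There is a countable set $\Sigma\subset(0,\infty)$, bounded away from zero, with the following property. If $\alpha v\notin\Sigma$, there are $\delta_0,C>0$ such that all smooth data with $\delta\le\delta_0$ give a global solution of (\ref{eom}). For this solution there are a $C^1$ function $y(t)$ and a velocity $c_\infty=\lim_{t\to\infty}\dot y$, $|c_\infty|\le C\delta$, such that as $t\to\infty$
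\begin{equation}\label{main}
(u,u_t,\theta_t,\theta_x)(t,y(t)+\xi)\to\big(H(\gamma_\infty\xi),\,-c_\infty\gamma_\infty H'(\gamma_\infty\xi),\,0,\,0\big)
\end{equation}
in $H^1\times(L^2)^3$ on every bounded interval of $\xi$. Here $\gamma_\infty=(1-c_\infty^2)^{-1/2}$.}

\medskip
The antikink is covered by $\kappa\to-\kappa$. Until the end of Section 3 we allow a general even potential ${\cal V}(I)$. Thus $W\ge0$ is smooth and even, $W>0$ on $(-\beta,\beta)$, $W(\beta)=0$, $W''(\beta)=1$, and $H$ is the odd increasing kink.

The operator $L=-\partial_x^2+W''(H)$ has continuous spectrum $[1,\infty)$ and simple eigenvalues $0<\omega_1^2<\dots<\omega_N^2<1$ besides zero. Its real eigenfunctions $Y_0=H',Y_1,\dots,Y_N$ have parities $(-1)^j$. For a multi-index $m\in\mathbb N_0^N$ put $\Omega_m=\sum m_j\omega_j$ and $|m|=\sum m_j$. Let $e_j$ be the unit multi-indices. We write $n<m$ if $n\neq m$ and all $n_j\le m_j$. Let $\cR$ be the finite set of minimal $m$ with $\Omega_m>1$.

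Starting from $\Phi_{e_j}=Y_j$, define for $|m|\ge2$
\begin{equation}\label{G}
G_m=[z^m]\,W'\Big(H+\sum_{0<n<m}z^n\Phi_n\Big),\qquad (L-\Omega_m^2)\Phi_m=-G_m ,
\end{equation}
where $[z^m]$ extracts a Taylor coefficient. The second equation is solved in $L^2$ when $\Omega_m<1$, which is possible under (C2) below. Both functions have parity $-(-1)^{\sigma_m}$, where $\sigma_m=\sum(j+1)m_j$. Let $g_m$ be the solution of $Lg=\Omega_m^2g$ with this parity and with $g(0)=1$ or $g'(0)=1$. The three conditions are:

\begin{itemize}
\item[(C1)] $Lg=g$ has no nonzero bounded solution.
\item[(C2)] The numbers $\Omega_m<2$ are pairwise distinct and differ from $1$.
\item[(C3)] $\Gamma_m:=\int G_mg_m\,dx\ne0$ for every $m\in\cR$.
\end{itemize}

\noindent{\bf Proposition.} {\it Conditions (C1)--(C3) imply the conclusion of the theorem.}

\medskip
Global existence and orbital stability need none of these conditions. In a backward light cone the energy inequality bounds $u$. The identities
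\[
(\partial_t\mp\partial_x)\left[(u_t\pm u_x)^2+f^2(\theta_t\pm\theta_x)^2\right]=-2W'(u)(u_t\pm u_x)
\]
then bound the first derivatives. Since (\ref{eom}) is semilinear, smooth solutions are global. The energy inequality also shows that they are continuous in time in the norm (\ref{delta}). They conserve
\[
E=\int\left[\tfrac12(u_t^2+u_x^2)+W+\cH_\theta\right]dx,\qquad P=-\int(u_tu_x+\cP_\theta)\,dx .
\]
As in \cite{HPW}, expand $E$ around the translate of $H$ for which the deviation is orthogonal to $H'$. The operator $L$ is coercive on such deviations. By continuity in time, the distance (\ref{delta}) to this translate stays below $C\delta$.

\section{Excited kink in motion}

We need an approximate solution that carries the internal oscillations. At rest it is the refined profile of Cuccagna and Maeda \cite{CM}. We construct it in a form that can be boosted.

Let $\cA$ be the algebra of polynomials in $z,\bar z\in\mathbb C^N$ modulo the ideal generated by $z^m,\bar z^m$, $m\in\cR$. It has the finite basis $z^m\bar z^n$ with $\Omega_m,\Omega_n<1$. Consider the derivation
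\[
Z=i\sum_j\varpi_j\,(z_j\partial_{z_j}-\bar z_j\partial_{\bar z_j}),\qquad \varpi_j=\omega_j+\sum_{n\ne0}\varpi_{jn}|z^n|^2,
\]
with finitely many real $\varpi_{jn}$. It acts on $\cA$. It kills the monomials with $m=n$, and by (C2) it is invertible on the span of the others. Hence $\ker Z\cap\operatorname{im}Z=0$. The automorphisms $e^{tZ}$ grow at most polynomially in $t$.

We solve, by induction on the degree,
\[
Z^2\Phi-\Phi''+W'(\Phi)=0\ \text{ in }\cA,\qquad \Phi=H+\sum_{|m|+|n|\ge1} z^m\bar z^n\Phi_{mn}(x),
\]
with real $\Phi_{mn}=\Phi_{nm}$ of parity $-(-1)^{\sigma_m+\sigma_n}$ and with $\Phi_{m0}=\Phi_m$. At each step one inverts $L-(\Omega_m-\Omega_n)^2$ below the continuum. By (C2) there is a kernel only if $m=n$ or $m-n=\pm e_j$. In the first case the source is odd, hence orthogonal to $Y_0$. For $m=n+e_j$ the source contains the term $2\omega_j\varpi_{jn}Y_j$, and $\varpi_{jn}$ is chosen to make it orthogonal to $Y_j$. All $\Phi_{mn}$ decay exponentially with their derivatives.

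The function $e^{tZ}\Phi(x)$ is an exact $\cA$-valued solution of (\ref{eom}) with constant $\theta$. Its boost is $e^{tZ/\gamma}U_1(x-ct)$, where $\gamma=(1-c^2)^{-1/2}$ and
\[
U_1(\xi)=e^{-c\gamma\xi Z}\Phi(\gamma\xi),\qquad U_2:=D_0U_1,\qquad D_0:=\gamma^{-1}Z-c\,\partial_\xi .
\]
Expanding in the basis, we regard $U=(U_1,U_2)$ as a real function of $\xi,c,z$. Put $Q=\sum_{m\in\cR}|z^m|$. A monomial of the ideal other than a generator is $O(|z|Q)$. Therefore, for $|c|+|z|\le C\delta$,
\begin{equation}\label{res}
\begin{aligned}
D_0U_1-U_2&=O(\delta Q\rho^4),\\
D_0U_2-U_1''+W'(U_1)&=\sum_{m\in\cR}(z^m+\bar z^m)G_m+O(\delta Q\rho^4).
\end{aligned}
\end{equation}
These estimates can be differentiated in $\xi$. Here $\rho=\sech(\rho_0\xi)$, with $\rho_0>0$ so small that all the decaying functions just constructed are $O(\rho^4)$. In particular $|U_1'|+|U_2|\le C_0\rho^4$.

In $\cA$ the energy density $\varepsilon$ of $U$ obeys $D_0\varepsilon=(U_2U_1')'$ and $D_0(U_2U_1')=(\varepsilon-2W)'$. Integration gives $ZE(U)=ZP(U)=0$. Integration of the first law against $\xi$ gives $P(U)-cE(U)=\gamma^{-1}Z\int\xi\varepsilon$. So this element lies in $\ker Z\cap\operatorname{im}Z$ and vanishes. For the real function $U$ this means
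\begin{equation}\label{PcE}
P(U)-cE(U)=O(Q).
\end{equation}

\section{Massive and massless radiation. Decay near the kink}

We now prove the proposition.

\medskip\noindent{\it Weights.} Let $d(\xi)$ be smooth and even, with $|d'|\le1$ and $d=|\xi|$ for $|\xi|\ge1$. Let $\zeta_0$ be smooth, even and nondecreasing in $|\xi|$, equal to $\cosh K\xi$ for $|\xi|\le K$ and constant for $|\xi|\ge K+1$. Put
\[
\zeta=\zeta_0e^{-d/A},\qquad \varphi(\xi)=\int_0^\xi\zeta^2 .
\]
The ratio $\zeta_0^{-2}|\int_0^\xi\zeta_0^2|$ is at most $1/K$ for $|\xi|\le K$ and at most $|\xi|$ everywhere. Hence $|\varphi|\le K^{-1}(1+\xi^2)e^{2|\xi|/A}\zeta^2$. We fix $K$ so that, for all large $A$,
\begin{equation}\label{K}
C_0\rho^4|\varphi|\le\tfrac14\zeta^2 .
\end{equation}
This inequality will absorb the interaction of Goldstone waves with the kink.

The remaining parameters are chosen in the order $1\ll R\ll A\ll1/\delta$. Constants $C$ depend on none of them. Constants $C_A$ may depend on $R$ and $A$.

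\medskip\noindent{\it Modulation.} Write
\[
(u,u_t)(t,y+\xi)=U(\xi;c,z)+(\eta_1,\eta_2)(t,\xi),\qquad \eta_1,\eta_2\perp Y_0,\dots,Y_N .
\]
Let $\nabla U$ consist of $-U'$ and the derivatives of $U$ in $c,\operatorname{Re}z,\operatorname{Im}z$. At $c=z=0$ these form a basis of $(\operatorname{span}\{Y_j\})^2$. The implicit function theorem thus gives $C^1$ functions $y,c,z$ with $|c|+|z|+\|\eta_1\|_{H^1}+\|\eta_2\|\le C\delta$. Our aim is to prove that
\[
\Lambda^2(t)=Q^2+\int\zeta^4\left(\eta_1^2+\eta_1'^2+\eta_2^2+\cH_\theta\right)d\xi
\]
is integrable in time. Note that $\Lambda\le C\delta$.

Put $D=\partial_t-\dot y\partial_\xi$ and $F=W(U_1+\eta_1)-W(U_1)-W'(U_1)\eta_1$. Let $F_\eta,F_U$ be the derivatives of $F$ in $\eta_1,U_1$. By (\ref{res}),
\begin{gather}
D\eta_1=\eta_2+r_1,\qquad D\eta_2=\eta_1''-F_\eta+S+r_2,\label{eta}\\
(r_1,r_2)=-\cM\cdot\nabla U-\Big(0,\sum_{m\in\cR}(z^m+\bar z^m)G_m\Big)+O(\delta Q\rho^4),\label{r}
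\end{gather}
where $\cM=(\dot y-c,\ \dot c,\ \dot z-\gamma^{-1}Zz)$. Equivalently,
\begin{equation}\label{lin}
\partial_t\eta_1-\eta_2=\dot y\eta_1'+r_1,\qquad
\partial_t\eta_2+L\eta_1=\dot y\eta_2'+O(\delta|\eta_1|)+S+r_2 .
\end{equation}
The left sides are orthogonal to every $Y_j$. Pairing with these functions gives
\begin{equation}\label{mod}
|\cM|\le C(Q+\delta\Lambda),\qquad |r_1|+|r_1'|+|r_2|\le C(Q+\delta\Lambda)\rho^4,\qquad |\dot y|\le C\delta .
\end{equation}

\medskip\noindent{\it Energy and momentum of the radiation.} Define
\[
\cH=\tfrac12(\eta_2^2+\eta_1'^2)+F+\cH_\theta,\qquad \cP=\eta_2\eta_1'+\cP_\theta .
\]
Equations (\ref{gold}) and (\ref{eta}) give
\begin{equation}\label{bal}
D\cH=\cP'+j_0,\qquad D\cP=(\cH-2F)'+j_1,
\end{equation}
with
\begin{align*}
j_0&=-SU_2+F_U(U_2-r_1)+r_2\eta_2+r_1'\eta_1'+r_1F_\eta,\\
j_1&=-SU_1'+F_UU_1'+r_2\eta_1'+r_1'\eta_2 .
\end{align*}
The terms $S\eta_2$ and $S\eta_1'$, which the energy does not control, have cancelled. Since $F_U=O(\eta_1^2)$, we have $\int(|j_0|+|j_1|)\le C\Lambda^2$.

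We have no bound on $\int|\dot c|\,dt$. As in \cite{CLY}, where the idea is traced to Martel, we therefore correct the velocity using the conservation laws. Set
\[
s=\frac{P+\int\cP}{E-\int\cH}=\frac{P(U)+O(\Lambda)}{E(U)+O(\Lambda)} .
\]
From (\ref{PcE}), (\ref{mod}) and (\ref{bal}),
\begin{equation}\label{s}
|s|\le C\delta,\qquad |s-c|+|s-\dot y|\le C\Lambda,\qquad |\dot s|\le C\Lambda^2 .
\end{equation}

\medskip\noindent{\it Virial identities.} This step extends the large-scale virial estimate of \cite{KMM2,KMMV} to the system (\ref{eom}). Fix $T$, and let $\iint$ denote integration over $[0,T]\times\mathbb R$. Let $\cE$ stand for $C_A(\delta^2+\delta\int_0^T\Lambda^2dt)$. For two densities, $\simeq$ means that their integrals $\iint$ differ by at most $\cE$.

Suppose that $k(\xi)$ is bounded, $|k'|\le C\zeta^2$, and $|\varrho|\le C(\eta_1^2+\eta_1'^2+\eta_2^2+\cH_\theta)$. Then $\int|k'\varrho|\le C\delta\Lambda$ and $\frac d{dt}\int k\varrho=\int kD\varrho-\dot y\int k'\varrho$. Hence (\ref{s}) gives
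\begin{equation}\label{rule}
kD\varrho\simeq s\,k'\varrho .
\end{equation}
Because $|\dot s|\le C\Lambda^2$, this rule and its consequences remain true after multiplication by a smooth function of $s$.

Put $\eta_*=(\eta_1'+s\eta_2)/(1-s^2)$. For weights with $|k|+|k'|+|k''|\le C\zeta^2$ and for $p=2,3$ we obtain
\begin{gather}
\zeta^2\left[(1+s^2)\cH+2s\cP-2F\right]\simeq\varphi\,(j_1+sj_0),\label{va}\\
k(\eta_2^2-\eta_1'^2)\simeq-\tfrac{1-s^2}2k''\eta_1^2+k\,(\eta_1F_\eta-\eta_1S-r_1\eta_2-r_2\eta_1),\label{vb}\\
k'|\eta_1|^p+p\,k|\eta_1|^{p-2}\eta_1\eta_*\simeq0 .\label{vc}
\end{gather}
The first is (\ref{rule}) with weight $\varphi$, applied to (\ref{bal}). The second uses $\varrho=\eta_1\eta_2$, and then $\varrho=\eta_1^2$ with weight $k'$. The third uses $\varrho=|\eta_1|^p$, multiplied by $s$, and an integration by parts in $\xi$.

Introduce $w=\zeta\eta_*+\zeta'\eta_1$ and
\begin{align*}
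J_w&=\iint(w^2+\zeta^2\cH_\theta),& J_0&=\iint\rho^2\eta_1^2,\\
J_R&=\iint e^{-2|\xi|/R}\eta_1'^2,& J_Q&=\int_0^TQ^2dt .
\end{align*}
With $k=d'\zeta^q$, relation (\ref{vc}) reads
\[
(k'-pk\zeta'/\zeta)\,|\eta_1|^p\simeq-p\,k\zeta^{-1}|\eta_1|^{p-2}\eta_1w .
\]
The bracket equals $(p-q)\zeta^q/A$ for $|\xi|\ge K+1$. Take $(p,q)=(3,2)$ and $(2,4)$, and use $|\eta_1|\le C\delta$ and the Cauchy--Schwarz inequality. The results are
\begin{equation}\label{hardy}
\iint\zeta^2|\eta_1|^3\le C_A\delta J_w+\cE,\qquad \iint\zeta^4\eta_1^2\le C_A(J_w+J_0)+\cE .
\end{equation}

The square bracket in (\ref{va}) equals
\[
(1-s^2)^2\eta_*^2+(1-s^2)\left[\tfrac12(\eta_2^2-\eta_1'^2)-F\right]+(1+s^2)\cH_\theta+2s\cP_\theta .
\]
Apply (\ref{vb}) with $k=\zeta^2$. Then apply (\ref{vc}) with $p=2$, $k=\zeta\zeta'$, which gives $\zeta^2\eta_*^2\simeq w^2+\zeta\zeta''\eta_1^2$. Since $\frac12\eta_1F_\eta-F=O(|\eta_1|^3)$, we find
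\begin{multline*}
(1-s^2)^2\left[w^2+\tfrac12\zeta^2(\log\zeta)''\eta_1^2\right]+\zeta^2\left[(1+O(\delta))\cH_\theta+O(|\eta_1|^3)\right]\\
\simeq\varphi(j_1+sj_0)+\tfrac{1-s^2}2\zeta^2(r_1\eta_2+r_2\eta_1).
\end{multline*}
The function $(\log\zeta)''$ is bounded and supported in $|\xi|\le K+1$. By (\ref{K}), the terms with $S$ on the right are at most $\frac14\zeta^2\cH_\theta$. Relation (\ref{vb}) with $k=\rho^2$ gives $\iint\rho^2\eta_2^2\le C(J_0+J_R+J_Q)+\cE$. Using also (\ref{mod}), (\ref{hardy}) and $|\varphi|\le C|\xi|$, we arrive at
\begin{equation}\label{I}
J_w\le C\left(J_0+J_Q+\sqrt{J_QJ_R}\right)+\cE .
\end{equation}

Next, $\eta_1'=(1-s^2)(w-\zeta'\eta_1)/\zeta-s\eta_2$ and $|\zeta'/\zeta|\le C\rho+1/A$. Integration by parts gives $\|e^{-|\xi|/R}\eta_1\|\le C_R(\|e^{-|\xi|/R}\eta_1'\|+\|\rho\eta_1\|)$. So $J_R\le C(J_w+J_0)+\cE$ when $A$ is large in terms of $R$, and (\ref{I}) yields
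\begin{equation}\label{II}
J_w+J_R\le C(J_0+J_Q)+\cE .
\end{equation}
The same formula for $\eta_1'$, together with (\ref{hardy}) and (\ref{vb}) for $k=\zeta^4$, gives
\begin{equation}\label{V}
\int_0^T\Lambda^2dt\le C_A(J_w+J_0+J_Q)+\cE .
\end{equation}

\medskip\noindent{\it The core of the kink.} As in the smoothing argument of \cite{CM2}, we pass to frequencies. We claim that for every $\epsilon>0$ there is $R_0$ such that
\begin{equation}\label{obs}
\|\rho\psi_1\|\le\epsilon\|e^{-|\xi|/R_0}\psi_1'\|+R_0\big(\|i\Omega\psi_1-\psi_2\|_*+\|i\Omega\psi_2+L\psi_1\|_*\big)
\end{equation}
for all real $\Omega$, all $\psi_2\in L^2$ and all $\psi_1\in H^1$ orthogonal to the $Y_j$. Here $\|\cdot\|_*$ is the norm of $H^{-1}(-R_0,R_0)$.

Otherwise there are counterexamples with $R_0\to\infty$ and $\|\rho\psi_1\|=1$. They obey $|\psi_1|\le C_\epsilon(1+|\xi|)^{1/2}e^{|\xi|/R_0}$. A subsequence converges locally uniformly to a function $g$ with $\|\rho g\|=1$, $g'\in L^2$ and $g\perp Y_j$. Also $(1+|\Omega|)^{-1}(L-\Omega^2)\psi_1\to0$ in distributions. If $|\Omega|\to\infty$, this forces $g=0$. So we may assume that $\Omega$ converges, and then $Lg=\Omega^2g$. For $|\Omega|>1$ this contradicts $g'\in L^2$. For $|\Omega|=1$, the condition $g'\in L^2$ makes $g$ bounded, contrary to (C1). For $|\Omega|<1$ it makes $g$ an eigenfunction, contrary to orthogonality. This proves (\ref{obs}).

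Multiply $\eta$ by a time cutoff supported in $[0,T]$ and equal to $1$ on $[1,T-1]$. The end intervals cost $O(\delta^2)$. Apply (\ref{obs}) to the Fourier transform in $t$. Since $L^1\subset H^{-1}$, the right sides of (\ref{lin}), including $S$, are $O(Q+\delta\Lambda)$ in $\|\cdot\|_*$. By Plancherel's theorem, after renaming $\epsilon$,
\begin{equation}\label{III}
J_0\le\epsilon J_R+C_\epsilon J_Q+\cE\qquad\text{for all }R\ge R_0(\epsilon).
\end{equation}

\medskip\noindent{\it Damping of the internal modes.} We use the functional of \cite{KM,CMS}. Let $\vartheta_R=\vartheta(\xi/R)$, where $\vartheta$ is smooth, equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For $m\in\cR$ put $\Pi=\langle\vartheta_Rg_m,\eta_2+i\Omega_m\eta_1\rangle$. The function $g_m$ is bounded and orthogonal to all $Y_j$, and
\[
(L-\Omega_m^2)(\vartheta_Rg_m)=\vartheta_R''g_m-2(\vartheta_R'g_m)' .
\]
Let $\Xi=Q+\|e^{-|\xi|/R}\eta_1'\|+\|\rho\eta_1\|$. Then $|\eta_1|\le CR^{1/2}\Xi$ for $|\xi|\le2R$, and (\ref{r})--(\ref{mod}) give
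\[
\dot\Pi-i\Omega_m\Pi=-\sum_{n\in\cR}(z^n+\bar z^n)\langle g_m,G_n\rangle+O(R^{-1/2}\Xi)+O(C_A\delta\Lambda).
\]
Multiply by $\bar z^m$ and integrate over $[0,T]$. We have $|\Pi|\le C_A\Lambda$, and $\frac d{dt}z^n=i\Omega_nz^n+O(\delta\Lambda)$ for $n\in\cR$. So the left side contributes at most $\cE$. By (C2), every product $\bar z^m\bar z^n$, and every $\bar z^mz^n$ with $n\ne m$, has nonzero frequency. It is thus the time derivative of a quantity $O(\delta^2)$, up to $O(\delta\Lambda^2)$. Only $\Gamma_m|z^m|^2$ remains. Summing over $m$ and using (C3), we get for large $R$
\begin{equation}\label{IV}
J_Q\le CR^{-1}(J_0+J_R)+\cE .
\end{equation}

\medskip\noindent{\it End of the proof.} For a fixed small $\epsilon$, (\ref{II}) and (\ref{III}) give $J_w+J_R+J_0\le CJ_Q+\cE$. For large $R$, (\ref{IV}) then bounds all four quantities by $\cE$. Fix $R$ and then $A$. For small $\delta$, (\ref{V}) yields, as $T\to\infty$,
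\[
\int_0^\infty\Lambda^2dt\le C_A\delta^2 .
\]
For a large constant $C_1$, the quantity $\sum_{\cR}|z^m|^2+\int\zeta^4(\cH+C_1\eta_1^2)$ is comparable to $\Lambda^2$. By (\ref{bal}) its derivative is $O(\Lambda^2)$. Hence $\Lambda\to0$. Since $\cR$ contains a multiple of each $e_j$, also $z\to0$. By (\ref{s}), $s$ has a limit $c_\infty$, which is also the limit of $c$ and $\dot y$. This proves (\ref{main}) and the proposition.

\section{Higgs potential: internal frequencies}

Return to (\ref{W}) and put $B=\cosh\beta$. The operator $\partial_x-H''/H'$ intertwines $L$ with
\[
L_1=-\partial_x^2+1-\frac B{\cosh x+B},
\]
whose eigenvalues are $\omega_1^2,\dots,\omega_N^2$. The potential decreases with $B$. So each $\omega_j$ exists on an open half-line of $\beta$, where it is analytic and decreasing. The potential of $L_1$ is positive, exponentially small for $|x|<(1-\epsilon)\beta$, and at least $\frac12$ for $|x|>\beta$. Comparison with square wells gives
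\begin{equation}\label{well}
\beta\omega_j\to p_j:=j\pi/2\qquad(\beta\to\infty).
\end{equation}

\medskip\noindent{\it Condition (C1).} Let $\psi(x;B)$ solve $L_1\psi=\psi$ with $\psi(+\infty)=1$. If (C1) fails, $\psi$ is bounded, hence even or odd, and $\psi(0)\psi'(0)=0$. But
\begin{equation}\label{wr}
(\psi\,\partial_B\psi'-\psi'\partial_B\psi)\big|_{x=0}=\int_0^\infty\frac{\psi^2\cosh x}{(\cosh x+B)^2}\,dx>0 .
\end{equation}
So the zeros in $B$ are simple, and (C1) fails only at isolated values.

\medskip\noindent{\it The wall.} At large $\beta$ the kink consists of two distant walls. Put $\ell=\beta-1$, $h=1/\ell$ and $X=x-\ell$. Then, exactly,
\begin{equation}\label{wall}
\begin{aligned}
H-\beta&=\chi_0(X)+\log(1+e^{-\beta-x}),&\chi_0&=-\log(1+e^{1-X}),\\
W(\beta+\chi)&=W_\infty(\chi)\Big(\frac{1-e^{-2\beta-\chi}}{1-e^{-2\beta}}\Big)^2,\quad&W_\infty&=\tfrac12(1-e^\chi)^2 .
\end{aligned}
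\end{equation}
Consider formal solutions $\chi=\chi_0+\sum_{n\ne0}z^n\chi_n(X)$, with $z_j\propto e^{i\omega_jt}$, of
\begin{equation}\label{morse}
\chi_{tt}-\chi_{XX}+W_\infty'(\chi)=0 .
\end{equation}
For the moment the $\omega_j$ are independent small complex parameters, and we work to a fixed finite order. Let $\varkappa_n=(1-\Omega_n^2)^{1/2}$. Volterra iteration from $+\infty$ determines the $\chi_n$ from arbitrary tail coefficients $\tau_n$. Since $W_\infty^{(k)}(\chi_0)=O(e^X)$ at $-\infty$ for $k\ge1$, the $\chi_n$ become free waves there:
\begin{equation}\label{free}
\chi_n=\begin{cases}\tau_ne^{-\varkappa_nX}+O(e^{-3X/2}),&X\to+\infty,\\[2pt]
a_n\cos\Omega_nX+b_n\Omega_n^{-1}\sin\Omega_nX+O(e^{X/2}),&X\to-\infty .\end{cases}
\end{equation}
The $a_n,b_n$ are polynomials in the $\tau_{n'}$, $n'\le n$, with coefficients analytic in the frequencies. They are affine in $\tau_n$. Write $a=\sum a_nz^n$ and $b=\sum b_nz^n$. At zero frequencies the solution is $\chi_0(X+a)$, so that
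\begin{equation}\label{tail}
b=0,\qquad \tau_n=-[z^n]\,e^{1-a}\qquad(\omega=0).
\end{equation}
Hence, for small frequencies, the $a_n$ can be taken as the independent variables.

The linear problem is solved explicitly. With $\varkappa=\sqrt{1-\omega^2}$, the decaying solution is
\[
\Big(\partial_X+\frac{\chi_0''}{\chi_0'}\Big)\Big[e^{-\varkappa X}\,{}_2F_1\big(\varkappa+i\omega,\varkappa-i\omega;1+2\varkappa;-e^{1-X}\big)\Big].
\]
Indeed, the square bracket solves the partner equation with potential $1/(1+e^{1-X})$. By the connection formula for ${}_2F_1$, the solution is asymptotic at $-\infty$ to a multiple of $\cos(\omega X-\Theta)$, where
\begin{align}
\Theta(\omega)&=\omega+\arg\frac{\Gamma(1+2i\omega)}{\Gamma(\varkappa+i\omega)\Gamma(1+\varkappa+i\omega)}\notag\\
&=\omega+\arcsin\omega+\sum_{r=1}^\infty\Big(2\arctan\frac\omega{r+\varkappa}-\arctan\frac{2\omega}r\Big).\label{Theta}
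\end{align}
The linear term cancels, so $\Theta=\sum_{k\ge1}\Theta_k\omega^{2k+1}$.

\emph{All $\Theta_k$ are nonzero.} To see this, differentiate (\ref{Theta}):
\[
\Theta'=1+\frac1\varkappa+\sum_{r=1}^\infty\left[\frac2{r^2+1}\Big(\frac1\varkappa+\frac{r(r^2-1)}{r^2+1+2r\varkappa}\Big)-\frac{2r}{r^2+4\omega^2}\right].
\]
For $q\ge0$ one has
\[
\frac1{q+\varkappa}=\frac1\pi\int_1^\infty\frac{\sqrt{t-1}}{q^2+t-1}\,\frac{dt}{t-\omega^2},
\]
so the coefficients of this function in powers of $\omega^2$ are positive and decreasing. Consequently
\[
(2k+1)\Theta_k=t_k-(-1)^k\,2^{2k+1}\sum_{r\ge1}r^{-2k-1},
\]
where $0<t_k\le t_1=\frac12+\sum_{r\ge2}(3r^{-2}-2r^{-3})<4$. The second term exceeds $8$ in modulus, which proves the claim.

\medskip\noindent{\it Matching to the kink.} By (\ref{wall}), on $x\ge0$ the difference $W^{(k)}(H)-W^{(k)}_\infty(\chi_0)$ is $O(e^{-\beta})$ for every $k$, and it is $O(e^{-\beta-x})$ for $k=2$. Compare the functions $\Phi_n$ of (\ref{G}) with the $\chi_n$ that have the same frequencies and the same tails. Suppose that the $a_{n'}$ with $n'<n$ stay bounded as $\beta\to\infty$.

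On $X\ge0$ the difference $\Phi_n-\chi_n$ solves a Volterra equation with source $O((1+|a_n|)e^{-\beta-3X/2})$. On $-\ell\le X\le0$ the homogeneous solutions grow at most linearly, because the frequencies are now real. Variation of constants therefore loses only powers of $\beta$ there. By induction on $n$, the values $\Phi_n(0)$ and $\Phi_n'(0)$ agree with those of the free wave (\ref{free}) at $X=-\ell$, up to
\begin{equation}\label{match}
O\big((1+|a_n|)e^{-\beta/2}\big).
\end{equation}

Normalize $Y_j$ by $a_{e_j}=1$. This does not affect the vanishing of any $\Gamma_m$. The parity of $Y_j$ and (\ref{well}) give the quantization rule
\begin{equation}\label{quant}
\omega_j\ell+\Theta(\omega_j)=p_j+O(e^{-\beta/3}).
\end{equation}

\medskip\noindent{\it Condition (C2).} Suppose that an integer relation $\nu_0+\sum\nu_j\omega_j=0$ holds for uncountably many $\beta$. By analyticity it holds for all large $\beta$, and (\ref{well}) gives $\nu_0=0$. The equation $\omega+h\Theta(\omega)=p$ has the analytic solution $\omega=p-h\sum_{k\ge1}(\Theta_k+O(h))p^{2k+1}$. Put $p=hp_j$ and $S_k=\sum\nu_jp_j^{2k+1}$. By (\ref{quant}), to all orders in $h$,
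\[
0=hS_0-\sum_{k\ge1}h^{2k+2}\,(\Theta_k+O(h))\,S_k .
\]
Since no $\Theta_k$ vanishes, all $S_k$ vanish successively. By Vandermonde's determinant all $\nu_j$ are zero. Thus $1,\omega_1,\dots,\omega_N$ are rationally independent outside a countable set of $\beta$. This implies (C2).

\section{Higgs potential: the golden rule in all orders}

Fix $m$ with $|m|\ge2$. We continue $\Gamma_m$ analytically to strong coupling, where $\Omega_m$ lies below the continuum, and show that it is nonzero there.

\medskip\noindent{\it Analytic continuation.} Let $I_m$ be the open half-line of $\beta$ on which the modes occurring in $m$ exist and $\Omega_n<1$ for all $n<m$. It contains every $\beta$ for which (C2) holds and $m\in\cR$. Near a point of $I_m$ choose $\nu$ with
\[
\sqrt{\max(1-\Omega_m^2,0)}<\nu<\min_{0<n<m}\varkappa_n .
\]
Work in the space with norm $\sup e^{\nu|x|}|\cdot|$. The $Y_j$ occurring in $m$, normalized by their tails, are analytic in $\beta$ in this space. For $n<m$, $|n|\ge2$, the operator $(-\partial_x^2+\varkappa_n^2)^{-1}(L-\Omega_n^2)$ is the identity plus an analytic compact operator, and it is invertible when (C2) holds. By the analytic Fredholm theorem, the $\Phi_n$ and $G_m$ are meromorphic in $\beta$. The function $g_m$ is analytic and has exponential growth rate less than $\nu$. Hence $\Gamma_m$ is meromorphic on all of $I_m$.

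Let $\beta$ be large and satisfy (C2). Then $\Phi_m$ is also defined. We have $g_m\sim\tilde\tau_me^{\varkappa_mX}$ at $+\infty$, with $\tilde\tau_m\ne0$ because $\Omega_m^2$ is not an eigenvalue. Green's formula and (\ref{G}) give
\begin{equation}\label{green}
\Gamma_m=\big[\Phi_m'g_m-\Phi_mg_m'\big]_{-\infty}^{+\infty}=-4\varkappa_m\tilde\tau_m\tau_m .
\end{equation}
It remains to show that $\tau_m\ne0$. The frequencies (\ref{well}) are almost commensurate, which produces small denominators. They are compensated by a cancellation that follows from the Poincar\'e symmetry of (\ref{morse}).

\medskip\noindent{\it Nonlinear response of the wall.} Regard $a$ and $b$ as functions of $t$. The asymptotic free field has value $a-1$ and $X$-derivative $1+b$ at $X=0$. The relation $b=\cB[a]$ defined by (\ref{free}) is a formal sum of multilinear Fourier multipliers. Their symbols are analytic near zero, and even by time reversal. Expanding the symbols and using (\ref{tail}), we have
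\[
\cB=\cB_2+\cB_4+\cdots,
\]
where $\cB_{2k}$ is a series in $a,\dot a,\ddot a,\dots$ with $2k$ derivatives in each term. The linear part of $\cB$ has the symbol $\Omega\tan\Theta(\Omega)=O(\Omega^4)$.

Differentiation in the frequencies at zero gives formal solutions whose terms are polynomials in $t$, for any polynomial $a(t)$. Such a solution, decaying at $X=+\infty$, is determined by $a$. Indeed, take the lowest-order term of the difference of two of them. Its leading coefficient in $t$ is a multiple of $\chi_0'$, and $\chi_0'(-\infty)=1$.

The symmetries $\partial_X$ and $t\partial_X+X\partial_t$ preserve this class. They change $(a,b)$ by $(1+b,\ \ddot a)$ and $(t(1+b),\ t\ddot a+\dot a)$, respectively. Therefore
\[
\cB'[a]\,(1+\cB[a])=\ddot a,\qquad \cB'[a]\,\big(t+t\cB[a]\big)=t\ddot a+\dot a ,
\]
where $\cB'$ is the linearization. Set $t=0$ and collect terms with the same number of derivatives.

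The lowest terms give $\partial\cB_2/\partial a=\ddot a$ and $\partial\cB_2/\partial\dot a=\dot a$. Since $\cB_2$ has no linear term,
\[
\cB_2=a\ddot a+\tfrac12\dot a^2 .
\]
The next terms give $\partial\cB_4/\partial a=-\cB_2'\cB_2$ and $\partial\cB_4/\partial\dot a=-\cB_2'(t\cB_2)|_{t=0}$. Both right sides are cubic in $a$. So $\cB_4$ is a quartic expression plus multiples of $\ddot a^2$ and $d^4a/dt^4$. In particular, \emph{every nonlinear term of $\cB_2+\cB_4$ has even degree in $a$}.

For frequencies $O(h)$ and bounded $a_{n'}$, $n'<n$, it follows that
\begin{equation}\label{resp}
b_n=\Omega_n\tan\Theta(\Omega_n)\,a_n+O(h^2)\sum|a_{n^{(1)}}\cdots a_{n^{(2k)}}|+O(h^6).
\end{equation}
The sum runs over the decompositions of $n$ into two or four nonzero multi-indices.

\medskip\noindent{\it The two walls together.} By (\ref{quant}), up to exponentially small terms,
\[
\Omega_n\ell=\frac\pi2\sum jn_j-\Delta_n,\qquad \Delta_n=\sum n_j\Theta(\omega_j)=O(h^3).
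\]
The parity $-(-1)^{\sigma_n}$ of $\Phi_n$ and the matching estimate (\ref{match}) then give
\begin{equation}\label{bc}
b_n=\Omega_n\tan\Delta_n\;a_n\quad(|n|\text{ odd}),\qquad
a_n=-\Omega_n^{-1}\tan\Delta_n\;b_n\quad(|n|\text{ even}),
\end{equation}
with errors $O((1+|a_n|)e^{-\beta/4})$. We show by induction on $|n|$, for $n\le m$, that
\begin{equation}\label{ind}
a_n=O(h^4)\quad(|n|\text{ even}),\qquad a_n=O(h^2)\quad(|n|\ge3\text{ odd}).
\end{equation}

If $|n|$ is even, (\ref{resp}) gives $b_n=O(h^4)a_n+O(h^2)$, and (\ref{bc}) gives $a_n=O(h^2)b_n$. Hence $a_n=O(h^4)$.

If $|n|\ge3$ is odd, every product in (\ref{resp}) contains a factor $a_{n'}$ with $|n'|$ even. That factor is $O(h^4)$. Thus
\[
\Omega_n\big(\tan\Delta_n-\tan\Theta(\Omega_n)\big)\,a_n=O(h^6).
\]
The coefficient of $a_n$ equals
\[
\Theta_1h^4\Big(\sum n_jp_j\Big)\Big[\sum n_jp_j^3-\Big(\sum n_jp_j\Big)^3\Big]+o(h^4).
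\]
The square bracket is strictly negative and $\Theta_1\ne0$. So $a_n=O(h^2)$, and (\ref{ind}) is proved.

Consequently $a\to\sum z_j$ as $\beta\to\infty$, through order $m$. By (\ref{tail}) and continuity in the frequencies,
\[
\tau_m\to\frac{(-1)^{|m|+1}\,e}{m_1!\,m_2!\cdots}\ne0 .
\]
By (\ref{green}), the meromorphic function $\Gamma_m$ is not identically zero, so its zeros are countable. There are countably many $m$. Hence (C1)--(C3) all hold outside a countable set of $\beta$.

\medskip\noindent{\it Weak coupling.} For $1<B<3$,
\[
\tfrac12\sech^2\tfrac x2<\frac B{\cosh x+B}<\tfrac32\sech^2\tfrac x2 .
\]
These P\"oschl--Teller wells have one and two bound states, respectively, and each has a threshold resonance. By Sturm comparison, $N=2$ and (C1) holds. As $B\to1$ we have $\omega_1^2\to\frac34$ and $\omega_2\to1$. So for $B$ near $1$ condition (C2) holds, and $\cR$ consists of the three multi-indices with $|m|=2$.

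Put $\varkappa=\sqrt{1-\omega_2^2}$. The solution $\psi\sim e^{-\varkappa x}$ of $L_1\psi=(1-\varkappa^2)\psi$ is analytic near $(B,\varkappa)=(1,0)$, where it equals $\tanh(x/2)$. By (\ref{wr}), the eigenvalue condition $\psi(0)=0$ defines $B$ as an analytic function of $\varkappa$ near $0$. The functions $W''(H)$ and $\sinh\beta\;W'''(H)=(\cosh x+B)\,\partial_xW''(H)$ are analytic at $B=1$.

Write $\sinh\beta\;\Gamma_m$ as twice an integral over $x>0$. If $m\ne2e_2$, the integrand decays exponentially, uniformly in small complex $\varkappa$. If $m=2e_2$, it does so after subtraction of two terms $c_\pm(\varkappa)e^{(-2\varkappa\pm ik)x}$, where $k=\sqrt{3-4\varkappa^2}$ and the $c_\pm$ are analytic. These terms integrate to $c_\pm/(2\varkappa\mp ik)$.

So all three amplitudes are analytic at $\varkappa=0$. None vanishes identically, by the strong-coupling computation. Their zeros therefore cannot accumulate at $B=1$. Together with the proposition, this completes the proof of the theorem.

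\section*{Conclusion}

For all nonzero couplings outside a countable set, the dilaton-axion kink locally attracts every small smooth perturbation, modulo translations, boosts and dilaton shifts. The Goldstone waves leave the soliton, all internal oscillations die out, and the velocity converges. Solutions with constant $\theta$ give the same statement for the double sinh-Gordon kink. The proposition applies to other even double-well potentials ${\cal V}(I)$ once (C1)--(C3) are checked.

The convergence is local in space, and no rate is claimed. We have not located the exceptional couplings or decided whether stability fails at any of them. The value $\alpha=0$ is also not covered. There the theory reduces to the quartic model and a free field, and the kink has a threshold resonance. An arbitrarily weak dilaton-axion coupling turns this resonance into a second internal mode, which is then damped by radiation.

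\begin{thebibliography}{30}

\bibitem{K1} \textit{Kechkin O. V.} // Kink in the dilaton-axion theory with a potential possessing dilaton shift symmetry. arXiv:2308.08626.

\bibitem{K2} \textit{Kechkin O. V.} // Kink in dual dilaton-axion theories with potential. arXiv:2308.11046.

\bibitem{HPW} \textit{Henry D. B., Perez J. F., Wreszinski W. F.} // Commun. Math. Phys. 1982. {\bf 85}, P. 351.

\bibitem{KMM1} \textit{Kowalczyk M., Martel Y., Mu\~noz C.} // J. Amer. Math. Soc. 2017. {\bf 30}, P. 769.

\bibitem{KM} \textit{Kowalczyk M., Martel Y.} // Kink dynamics under odd perturbations for (1+1)-scalar field models with one internal mode. arXiv:2203.04143.

\bibitem{CM} \textit{Cuccagna S., Maeda M.} // Asymptotic stability of kink with internal modes under odd perturbation. arXiv:2203.13468.

\bibitem{KMMV} \textit{Kowalczyk M., Martel Y., Mu\~noz C., Van Den Bosch H.} // A sufficient condition for asymptotic stability of kinks in general (1+1)-scalar field models. arXiv:2008.01276.

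\bibitem{CLY} \textit{Chen G., Li Y., Yang Z.} // Asymptotic stability of moving kinks with an internal mode. arXiv:2611.13279.

\bibitem{SW} \textit{Soffer A., Weinstein M. I.} // Invent. Math. 1999. {\bf 136}, P. 9.

\bibitem{HKS} \textit{Habib S., Khare A., Saxena A.} // Statistical mechanics of double sinh-Gordon kinks. arXiv:cond-mat/9808008.

\bibitem{KMM2} \textit{Kowalczyk M., Martel Y., Mu\~noz C.} // Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes. arXiv:1903.12460.

\bibitem{CM2} \textit{Cuccagna S., Maeda M.} // The asymptotic stability on the line of ground states of the pure power NLS with $0<|p-3|\ll1$. arXiv:2404.14287.

\bibitem{CMS} \textit{Cuccagna S., Maeda M., Scrobogna S.} // Small energy stabilization for 1D nonlinear Klein Gordon equations. arXiv:2206.08012.

\end{thebibliography}
\end{document}
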